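\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\ret}{\Box^{-1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[The late-time tail of the soliton]{The late-time tail of the soliton for the focusing critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equation $\pr_{tt}\psi-\Delta\psi=\psi^5$ in $\R^3$ has a family of unstable solitons. We determine the leading term of the difference between a solution with localized data and the soliton to which it converges, assuming neither symmetry nor smallness. Near the soliton this term is of order $t^{-2}$. It is an explicit function of the initial and the final soliton, and it vanishes only when these are translates of each other. On the stable manifold of Krieger and Schlag it is nonzero on an open dense set.
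\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of
\begin{equation}\label{eq:nlw}
\Box\psi=\pr_{tt}\psi-\Delta\psi=\psi^5
\end{equation}
in $\R^3$. We write $\psi[t]=(\psi(t),\pr_t\psi(t))$ and $\cE=\dot H^1\times L^2$. The static solutions $\phi(x,a)=(3a)^{1/4}(1+a|x|^2)^{-1/2}$ and their negatives are best labelled by the coefficient $m$ of $|x|^{-1}$ at infinity, which we call the \emph{charge}:
\[
\phi_m(x)=m\,(m^4/3+|x|^2)^{-1/2},\quad m\ne0,\qquad \phi(\cdot,a)=\phi_{(3/a)^{1/4}}.
\]
A \emph{soliton} is a solution which equals some $\phi_m(x)$ in a suitable inertial frame, its rest frame. It is determined by its charge and its world line. If its velocity is $\ell$, its four-velocity is $u=(1,\ell)/\sqrt{1-|\ell|^2}$. For $X=(t,x)$ we use the product $X\cdot X'=tt'-x\cdot x'$.

Let $g_0$ be the ground state of $-\Delta-5\phi(\cdot,1)^4$, with eigenvalue $-k_0^2$. Krieger and Schlag \cite{KS} considered small radial $f=(f_1,f_2)\in H^3\times H^2$, supported in a fixed ball, with $\la k_0f_1+f_2,g_0\ra=0$. They found a correction $h(f)$ such that the solution with data
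\begin{equation}\label{eq:data}
\psi[0]=\big(\phi(\cdot,1)+f_1+h(f)g_0,\ f_2\big)
\end{equation}
is global, and $\psi-\phi(\cdot,a_\infty)$ scatters and is $O(t^{-1})$ in $L^\infty$, for some $a_\infty$ near $1$. The rate $t^{-1}$ is that of the radiation near the light cone. It leaves open how fast the soliton is approached in the region where the soliton lives. We shall see that for these solutions
\begin{equation}\label{eq:radial}
\psi(t,x)=\phi(x,a_\infty)+\frac{16\,(a_\infty^{5/4}-1)}{t^2}\,\pr_a\phi(x,a_\infty)+o(t^{-2})
\end{equation}
locally uniformly in $x$, and that $a_\infty\ne1$ for generic data.

This is a special case of a law which needs neither symmetry nor smallness. For $p=2,3$ let
\[
\|f\|_{\cX_p}=\sum_{k=0}^2\|\la x\ra^{p-\frac12+k}\nabla^kf_1\|_2+\sum_{k=0}^1\|\la x\ra^{p+\frac12+k}\nabla^kf_2\|_2 .
\]

\begin{theorem}\label{thm:main}
Let $Q_-$ be a soliton with charge $m_-$ and four-velocity $u_-$, or let $Q_-=0$, $m_-=0$. Let $f\in\cX_2$ be of any size. Assume that the solution of \eqref{eq:nlw} with $\psi[0]=Q_-[0]+f$ exists for $t\ge0$ and that
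\begin{equation}\label{eq:bubble}
\|\psi[t]-\psi_L[t]-P^t[t]\|_{\cE}\to0\qquad(t\to\infty),
\end{equation}
where $\psi_L$ is a free wave of finite energy and the $P^t$ are solitons with a common velocity $\ell$, arbitrary charges $m(t)$ and arbitrary positions. Then $m(t)$ has a finite limit $m_+$. Let $u_+$ be the four-velocity belonging to $\ell$, and put
\[
q=m_+^5u_+-m_-^5u_- .
\]
\begin{enumerate}
\item[(i)] If $m_+\neq0$, there is a soliton $Q_+$ of charge $m_+$ and velocity $\ell_+=\ell$ such that $v=\psi-Q_+$ scatters in $\cE$ and, with $p=2$,
\begin{equation}\label{eq:bound}
|v(t,x)|\le C\,\la x-\ell_+t\ra^{-1}\la (t-|x|)_+\ra^{-p},\qquad t\ge0 .
\end{equation}
In the rest frame of $Q_+$, where $Q_+=\phi_{m_+}(x)$ and $q=(q^0,\vec q\,)$,
\begin{equation}\label{eq:tail}
\begin{split}
v(t,x)={}&\frac1{(t-|x|)^2}\Big(\frac43\,q^0\,\pr_m\phi_{m_+}(x)-\frac{64\,m_+}{9\sqrt3\,\pi}\,\vec q\cdot\nabla\phi_{m_+}(x)\Big)\\
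&-\frac83\,\frac{q^0t-\vec q\cdot x}{(t^2-|x|^2)^2}+o\Big(\frac1{\la x\ra(t-|x|)^2}\Big)
\end{split}
\end{equation}
uniformly as $t-|x|\to\infty$.
\item[(ii)] If $m_+\ne0$, $q=0$ and $f\in\cX_3$, then \eqref{eq:bound} holds with $p=3$.
\item[(iii)] If $m_+=0$, then $m(t)=\frac43\,(q\cdot u_+)(1-|\ell|^2)^{-1}t^{-2}+o(t^{-2})$.
\end{enumerate}
\end{theorem}

In case (i), $q=0$ holds exactly when $Q_+$ is a translate of $Q_-$. Otherwise, and in particular whenever $Q_-=0$, the local rate of convergence is exactly $t^{-2}$. Case (iii) is impossible if $m(t)$ has the sign of $m_-\ne0$. For radial solutions, \eqref{eq:bubble} holds whenever $\psi$ is global and does not scatter, by the soliton resolution of \cite{DKM} and the preprint \cite{Shen}; we do not use this.

To apply Theorem~\ref{thm:main} to the data \eqref{eq:data}, we recall the theorem of Krieger, Nakanishi and Schlag \cite[Theorem 2.1]{KNS}, rescaled and written as a graph in the direction $(g_0,0)$. There is a $C^1$ function $h$ on a neighborhood of zero in $\{f\in\cE:\la k_0f_1+f_2,g_0\ra=0\}$, with $h(0)=0$ and $Dh(0)=0$, such that the solution with data \eqref{eq:data} stays within $\cE$-distance $C\|f\|_\cE$ of the set of static solitons throughout its forward lifespan. If $h(f)$ is replaced by a different small number, the solution blows up in finite time or scatters to zero. In particular $h$ extends the function of \cite{KS}.

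\begin{theorem}\label{thm:manifold}
Let $B_\delta$ be the ball of radius $\delta$ about zero in
\[
\Sigma_0=\{f\in\cX_3:\la k_0f_1+f_2,g_0\ra=0\},
\]
with $\delta$ small. For $f\in B_\delta$ the solution with data \eqref{eq:data} is global and falls under Theorem~\ref{thm:main}(i) with $Q_-=\phi(\cdot,1)$. The constant in \eqref{eq:bound} is $O(\|f\|_{\cX_3})$, and so are the differences between the charges, velocities and initial positions of $Q_+$ and $Q_-$. Moreover,
\begin{equation}\label{eq:generic}
q(f)=q(f')=0\quad\Longrightarrow\quad|\la f_2-f_2',\pr_m\phi_{m_-}\ra|\le C\delta^{1/2}\|f-f'\|_{\cX_3}.
\end{equation}
Hence $q\neq0$ on an open dense subset of $B_\delta$. The same is true within the class of radial $H^3\times H^2$ data supported in $B(0,R)$, for each $R>1$.
\end{theorem}

For radial data $Q_+$ is at rest at the origin. Since $\pr_m=-12m^{-5}\pr_a$, formula \eqref{eq:tail} then gives \eqref{eq:radial}.

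The closest earlier result besides \cite{KS} is that of Beceanu \cite{Bec}, who treated even data in a scaling-critical class, in which no rate is to be expected. The behavior on the two sides of the manifold, suggested by the numerical studies \cite{BCT,Szp}, was established in \cite{KNS0,KNS}. Some localization is needed, since $m(t)$ can diverge for data of finite energy \cite{DK}. Kadar \cite{Kad} constructed solutions that converge to the soliton from prescribed data at null infinity; there the decay rate is an input. Exact tails are known for many waves that disperse to zero, see \cite{AAG,Hin,LO,LX}, and see \cite{Hin2} for a general framework allowing bound states at zero energy. The tail \eqref{eq:tail} is carried by the resonance and the zero modes of the linearized operator. We do not decide whether case (iii) occurs, or whether the exponent in (ii) is sharp.

The mechanism is as follows. Outside the light cone, $\psi^5$ is close to $Q_-^5$ and not to $Q_+^5$. This discrepancy sends into the cone the free wave
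\begin{equation}\label{eq:U}
U(X)=-\frac83\,\frac{q\cdot X}{(X\cdot X)^2}.
\end{equation}
The charge of the soliton changes at the rate $U$, and its center feels the force $4\pi m\nabla U$. That the scale is driven by an incoming free wave is already visible in the modulation equations of \cite{KS,Bec}. In place of the dispersive estimates of those papers we use a compactness argument and a Liouville theorem, in the spirit of \cite{Sim,MM}. We also borrow the use of energy flux and Hardy's inequality on light cones, as in \cite{Gri}, and perturbation theory outside a cone, as in \cite{DKM}.

In Section~\ref{sec:lin} we approximate $\psi$ by a chain of exact solitons. Section~\ref{sec:decay} contains the upper bounds, and the two theorems are proved in Sections~\ref{sec:tail} and~\ref{sec:manifold}. The Liouville theorem is proved in Section~\ref{sec:liouville}.

\section{The linearized problem}\label{sec:lin}

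Let $C(X)=\{(t-|x-y|,y):y\in\R^3\}$ be the backward light cone of $X$, and set
\[
\ret G(X)=\int\frac{G(t-|x-y|,y)}{4\pi|x-y|}\,dy,\qquad
\|G\|_{C(X)}=\sup_{x_0}\int\frac{|G(t-|x-y|,y)|}{|y-x_0|}\,dy .
\]
The operator $\ret$ is positive and Poincar\'e invariant, so $Q=\ret Q^5$ for every soliton. For $G=G(t,|x|)$,
\begin{equation}\label{eq:rad}
\ret G(t,x)=\frac1{2|x|}\int_{t-|x|}^{t+|x|}\int_{2\rho>s-t+|x|}G(s-\rho,\rho)\,\rho\,d\rho\,ds .
\end{equation}
We use without comment that $\int(\rho+|y|)^{-k}|x-y|^{-1}dy\les\rho^{3-k}(\rho+|x|)^{-1}$ for $k>3$.

Let $\psi$ have data $Q_-[0]+f$ with $f\in\cX_2$, and let $[0,T_+)$ be its maximal forward interval of existence. Let $\psi_0$ be the free wave with data $f$. We set $\psi=Q_-$ for $t<0$, so that
\begin{equation}\label{eq:int}
\psi=\psi_0+\ret\psi^5\qquad(0\le t<T_+).
\end{equation}
A dyadic piece of $f$ with $\la x\ra\approx\rho$ generates a wave supported in $|t-|x||\les\rho$. By rescaling the usual $\la t\ra^{-1}$ bound for compactly supported $H^2\times H^1$ data, this wave is at most $c_\rho\rho^{-p}(\rho+t)^{-1}$, with $\sum c_\rho^2\les\|f\|_{\cX_p}^2$. Hence
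\begin{equation}\label{eq:free}
|\psi_0|\les\|f\|_{\cX_p}\la t+|x|\ra^{-1}\la t-|x|\ra^{-p},
\end{equation}
with an additional factor $o(1)$ as $t-|x|\to\infty$. By persistence of regularity, $\psi$ is continuous and bounded on $[0,T']\times\R^3$ for $T'<T_+$. Regarding $\psi^4$ as a bounded potential, we get $|\psi|\le C_{T'}\la x\ra^{-1}$ there from Gronwall's inequality and finite speed of propagation.

For $\phi=\phi_m$ put $V=5\phi^4$ and $H=-\Delta-V$. The tangent space at $\phi$ of the seven-dimensional manifold of solitons is
\[
\cZ=\operatorname{span}\{\pr_m\phi,\ \pr_i\phi,\ t\pr_i\phi:\ i=1,2,3\}.
\]
Our main linear tool is the following statement.

\begin{prop}\label{prop:liou}
Let $b>0$, $c\in\R$, and let $v$ be continuous on $\R^{1+3}$. Suppose that for each integer $k$ there is $Z_k\in\cZ$ with $|v-Z_k|\le1$ on $\{bk<t-|x|<b(k+2)\}$. Then $v$ is bounded on each backward light cone. If also $v=c+\ret(Vv)$, then $v-c\,t\,\pr_m\phi\in\cZ$.
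\end{prop}

\subsection{A chain of solitons}
Fix $|\ell|<1$. Until further notice, implicit constants and the smallness of $\eta$ depend only on $\ell$.

\begin{defi}
The solution $\psi$ is \emph{$\eta$-close from time $T\ge0$} if there are a free wave $\psi_L$ of finite energy with $|\psi_L|\le\eta T^{1/2}(t+|x|)^{-1}$ for $t\ge T$, and solitons $P^s$ of velocity $\ell$, such that
\[
\|\psi[s]-\psi_L[s]-P^s[s]\|_\cE\le\eta\qquad(T\le s<T_+).
\]
We write $m(s)$ for the charge of $P^s$, $\lambda(s)=m(s)^2$ for its scale, and $y(s)$ for its position at time $s$.
\end{defi}

We assume this for the rest of this section and in the next. The letter $A$ denotes varying constants that may also depend on $Q_-$, $T$, $P^T$, and on upper bounds for $\|f\|_{\cX_2}$ and $\|\psi\|_{L^\infty([0,T]\times\R^3)}$.

\begin{lemma}\label{lem:cone}
Let $K\ge1$, $\eta\le\eta(K)$ and $T\le s<T_+$. Then $s+K\lambda(s)<T_+$, and
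\[
\|\psi[t]-\psi_L[t]-P^s[t]\|_\cE\les_K\eta\qquad(s\le t\le s+K\lambda(s)).
\]
If $\cO=\{t\ge T:\ |t-s|\le|x-y(s)|+K\lambda(s)\}$, then for all $X$ with $t<T_+$,
\begin{equation}\label{eq:kato}
\|\one_\cO(\psi-P^s)^4\|_{C(X)}\les_K\eta^4 .
\end{equation}
\end{lemma}

\begin{proof}
On $[T,\infty)$ we have $\|\one_\cO P^s\|_{L^5L^{10}}\les_K1$ and $\|\psi_L\|_{L^5L^{10}}\les\eta$. Solve
\[
\Box w=\one_\cO\big((P^s+\psi_L+w)^5-(P^s)^5\big),\qquad w[s]=(\psi-\psi_L-P^s)[s].
\]
Strichartz estimates on $O_K(1)$ time intervals give a solution on $[T,\infty)$ with $\|w[\cdot]\|_{L^\infty\cE}+\|w\|_{L^5L^{10}}+\|\Box w\|_{L^1L^2}\les_K\eta$. By finite speed of propagation, $\psi=P^s+\psi_L+w$ in $\cO\cap\{t<T_+\}$. This proves the first two claims.

The restriction $\tilde w(y)$ of a free wave to a light cone has $\|\nabla\tilde w\|_2^2$ bounded by the energy, by the flux identity. Moreover $\int\tilde w^4|y-x_0|^{-1}dy\les\|\nabla\tilde w\|_2^4$ by the inequalities of Hardy and Sobolev. Duhamel's formula and Minkowski's inequality now give $\|\one_{t\ge T}w^4\|_{C(X)}\les_K\eta^4$. The same bound for $\psi_L$ follows from its pointwise decay.
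\end{proof}

Put $t_0=T$, $\lambda_j=\lambda(t_j)$, $t_{j+1}=t_j+\lambda_j$, $P_j=P^{t_j}$ and $Y_j=(t_j,y(t_j))$. For two solitons with charges $m',m''$, velocities $\ell',\ell''$ and positions $y',y''$ at time $t_j$, let
\[
d_j=\lambda_j^{-1/2}|m'-m''|+|\ell'-\ell''|+\lambda_j^{-1}|y'-y''| .
\]
For $t_j\le s\le t_{j+1}$, Lemma~\ref{lem:cone} gives $\|P^s[s]-P_j[s]\|_\cE\les\eta$, whence
\begin{equation}\label{eq:slow}
d_j(P^s,P_j)\les\eta,\qquad|\lambda_{j+1}-\lambda_j|\les\eta\lambda_j,\qquad\lambda_j\le\lambda_0+C\eta t_j .
\end{equation}
So all $P^s$ have the same sign, which we take to be positive. Also $t_j\to T_+$, since otherwise $\lambda_j\to0$ would contradict the continuity of $\psi[t]$ at $\lim t_j$. The \emph{$j$-th frame} is obtained by replacing each function $G$ with $\lambda_j^{1/2}G(Y_j+\lambda_j\,\cdot)$. In it, $P_j$ becomes the soliton $P$ of charge $1$ and velocity $\ell$ through the origin.

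Let $x=\gamma(t)$ be the polygon through the $Y_j$, continued to $t<T$ with velocity $\ell$. Then $|\dot\gamma-\ell|\les\eta$. For $t<T_+$ define the distance $r(X)$ and the retarded time $\tau(X)$ by
\[
r=|x-\gamma(t)|,\qquad t-\tau=|x-\gamma(\tau)| .
\]
Let $X'\in C(X)$. Then $\tau(X')\le\tau(X)$, and $X'$ is not timelike separated from $(s,\gamma(s))$ for $s$ between these two times. Since $\gamma$ is uniformly timelike,
\begin{equation}\label{eq:geom}
|t'-s|\le|x'-\gamma(s)|\approx r(X')\qquad\text{for }\tau(X')\le s\le\tau(X).
\end{equation}
In particular, $C(X)\cap\{t'\ge T\}$ lies in the set $\cO$ belonging to $s=t_j$ if $2|\tau(X)-t_j|\le K\lambda_j$, or if $j=0$ and $\tau(X)\le T$.

If $Q,Q'$ have $d_j$-distance $O(\eta)$ from $P_j$, their world lines stay within $O(\eta(\lambda_j+|t-t_j|))$ of $\gamma(t)$. Differentiating in the parameters, we obtain for $\eta\le\eta(K)$
\begin{equation}\label{eq:sol}
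Q\les_K\frac{\lambda_j^{1/2}}{\lambda_j+r},\qquad|Q-Q'|\les_K\frac{\lambda_j^{1/2}d_j(Q,Q')}{\lambda_j+r}\qquad\text{if }|t-t_j|\le K(\lambda_j+r).
\end{equation}

Define the overlapping shells $S_j=\{t_j\le\tau\le t_{j+2}\}$. Fix a small spacetime ball $B$ centered at $\frac32(1,\ell)$, so that $B_j=Y_j+\lambda_jB\subset S_j\cap S_{j+1}$. Elements of $\cZ$ are real analytic, so restriction to $B$ embeds a small compact neighborhood $\mathcal N$ of $P$ in the soliton manifold into $L^2(B)$. Let $Q_j$ be a soliton which, in the $j$-th frame, minimizes $\|\psi-Q\|_{L^2(B)}$ over $\mathcal N$. By Lemma~\ref{lem:cone}, $d_j(Q_j,P_j)\les\eta$. The minimum is therefore interior, and $\psi-Q_j$ is orthogonal in $L^2(B_j)$ to the tangent space at $Q_j$. Let $m_j,\ell_j$ be the charge and velocity of $Q_j$, and put
\[
e_j=\sup_{S_j}|\psi-Q_j|,\qquad M_j=\max_{i\le j}m_i .
\]
Comparing $Q_j$ with $Q_{j+1}$ on $B_j$ gives
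\begin{equation}\label{eq:step}
d_j(Q_j,Q_{j+1})\les\lambda_j^{1/2}(e_j+e_{j+1}).
\end{equation}
It follows that for $i\le j$
\begin{equation}\label{eq:chain}
|\psi-Q_j|(X')\les\max_{i\le k\le j}e_k\qquad\text{if }X\in S_j,\ X'\in C(X),\ \tau(X')\ge t_i .
\end{equation}
Indeed, we may assume $i<j$ and $\tau(X')\le t_{i+1}$. By \eqref{eq:geom}--\eqref{eq:step}, the left side is at most $e_i+C\sum_{k=i}^{j-1}(e_k+e_{k+1})\lambda_k/(\lambda_k+r(X'))$. Finally $\sum_{i<k<j}\lambda_k=t_j-t_{i+1}\les r(X')$ by \eqref{eq:geom}.

\subsection{Rough bounds and the incoming wave}

\begin{lemma}\label{lem:rough}
On $\{T\le t<T_+,\ \tau\le t_{j+2}\}$ we have $|\psi|\le A\max_{i\le j}m_i^{-1}$ and $r|\psi|\le AM_j$. In particular $e_j\le A(1+C\eta)^j$.
\end{lemma}

\begin{proof}
If $X'\in C(X)$, then $|x'|\ge t-|x|-t'$. Therefore
\begin{equation}\label{eq:early}
|\psi(X')|\le A(t-|x|+|x'|)^{-1}\qquad\text{if }X'\in C(X),\ t'<T,\ t-|x|\ge2T+1 .
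\end{equation}
This gives $|\ret(\one_{t<T}\psi^5)|\le A\la X\ra^{-1}$ for $t-|x|\ge2T+1$. For the other points with $t\ge T$ the same bound holds, because $\one_{t<T}|\psi|\le A\tilde Q$ for a positive soliton $\tilde Q$, and $\ret\tilde Q^5=\tilde Q$.

Given $X$ as in the lemma, choose $i\le j$ with $X\in S_i$, or $i=0$ if $\tau(X)<T$. Since $|\psi|^5\les P_i^5+|\psi-P_i|^4|\psi|$, equation \eqref{eq:int} yields
\[
|\psi(X)|\le A\la X\ra^{-1}+\frac{C\lambda_i^{1/2}}{\lambda_i+r(X)}+C\,\ret\big(\one_{t\ge T}|\psi-P_i|^4|\psi|\big)(X).
\]
Restrict to $t\le T'<T_+$, where $\sup|\psi|$ and $\sup r|\psi|$ are finite. The last term is at most $C\eta^4\sup|\psi|$ by \eqref{eq:kato}. It is also at most $C\eta^4r(X)^{-1}\sup r|\psi|$. To see this, take $x_0=\gamma(\tau(X))$ and use \eqref{eq:geom} together with
\[
\frac{|x-x_0|}{|x-y|\,|y-x_0|}\le\frac1{|x-y|}+\frac1{|y-x_0|}.
\]
We absorb this term and let $T'\to T_+$.
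\end{proof}

We call $j$ \emph{large} if $t_j\ge A$ for a suitable $A$. Split \eqref{eq:int} as
\begin{equation}\label{eq:split}
\begin{split}
\psi-Q_j&=F_j+\ret\big(\one_{\tau\ge t_j/2}(\psi^5-Q_j^5)\big),\\
F_j&=\psi_0+\ret\big(\one_{\tau<t_j/2}(\psi^5-Q_j^5)\big).
\end{split}
\end{equation}
We only evaluate $F_j$ where $\tau\ge\frac34t_j$, and write $F_j^*$ for the supremum of $|F_j|$ there. For large $j$, such points have $t-|x|\ge\tau-|\gamma(\tau)|\gtrsim t_j$. Let $\Omega_j$ be the union of their backward cones, intersected with $\{\tau<t_j/2\}$. Using \eqref{eq:geom} with $s=t_j/2$ and $s=3t_j/4$, and then \eqref{eq:sol}, \eqref{eq:early} and Lemma~\ref{lem:rough}, we find for large $j$
\begin{equation}\label{eq:far}
r\gtrsim t_j+|X|,\qquad|\psi|+Q_j\le AM_j(t_j+|x|)^{-1}\qquad\text{on }\Omega_j .
\end{equation}
Together with \eqref{eq:free} this gives
\begin{equation}\label{eq:F}
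|F_j|\le AM_j^5\,t_j^{-2}(t_j+|x|)^{-1}\qquad\text{on }\{\tau\ge\tfrac34t_j\}.
\end{equation}

\section{The iteration scheme: decay}\label{sec:decay}

We now show that $e_j$ decays as fast as the incoming wave. Let
\[
I(j,L)=\{i\le j+L:\ t_{i+1}>t_j/2\}.
\]
We write $\cZ_P$ for the tangent space at $P$, and $u$ for the four-velocity of $P$.

\begin{lemma}\label{lem:blow}
Consider a sequence of solutions that are $\eta_n$-close from time $T_n$, with $\eta_n\to0$. Let $j=j_n$ satisfy $t_j\ge2T_n$ and $t_j/\lambda_j\to\infty$. Let $L_n\to\infty$, $\eps_n>0$, and assume that $e_i\le\eps_n$ for $i\in I(j,L_n)$. Suppose that $\eps_n^{-1}F_j(Y_j+\lambda_j\,\cdot)$ converges locally uniformly to a constant $c$. Then
\[
v_n:=\eps_n^{-1}(\psi-Q_j)(Y_j+\lambda_j\,\cdot)\longrightarrow c\,\big((u\cdot X)\,\pr_mP-Z_*\big)
\]
locally uniformly, where $Z_*$ is the $L^2(B)$-projection of $(u\cdot X)\pr_mP$ onto $\cZ_P$. If $F_j^*/\eps_n\to0$, then $e_j/\eps_n\to0$.
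\end{lemma}

\begin{proof}
Work in the $j$-th frame, with $\eps_n$ rescaled accordingly. The images $D_n$ of $\{\tau\ge t_j/2,\ t<T_+\}$ exhaust spacetime, by Lemma~\ref{lem:cone}. By \eqref{eq:split},
\[
v_n=F_j/\eps_n+\ret(V_nv_n),\qquad V_n=\one_{D_n}\sum_{k=0}^4\psi^kQ_j^{4-k}.
\]
Fix $K$ and let $|\tau(X)|\le K$. By \eqref{eq:sol}--\eqref{eq:chain}, $|v_n|\les_K1$ on $C(X)\cap D_n$ for large $n$. On these cones $P(X')\les_K\la X'\ra^{-1}$. By \eqref{eq:kato}, \eqref{eq:sol} and H\"older's inequality, $\|V_n-5\one_{D_n}P^4\|_{C(X)}\les_K\eta_n$. With $V^R=5\one_{|X|\le R}P^4$ we conclude that
\begin{equation}\label{eq:approx}
\lim_{R\to\infty}\limsup_{n\to\infty}\ \sup_{|\tau|\le K}\big|v_n-F_j/\eps_n-\ret(V^Rv_n)\big|=0 .
\end{equation}

For fixed $R$, the sequence $\ret(V^Rv_n)$ is bounded in $H^1_{\rm loc}$ by the energy inequality. So, along a subsequence, $v_n$ converges in $L^1_{\rm loc}$. To upgrade this, let $w=|v_n-v_{n'}|$, and fix a compact set and $\eps>0$. By \eqref{eq:approx} there are $R<R'$ such that, for large $n,n'$, we have $w\le\eps+\ret(V^Rw)$ on the compact set and $w\le\eps+\ret(V^{R'}w)$ on $\{|X|\le R\}$. The function $\ret P^4$ is bounded, and $\ret\ret$ is convolution with the bounded function $\frac1{8\pi}\one_{t>|x|}$. Hence $w\les\eps+\|w\|_{L^1(|X|\le R')}$ on the compact set. Thus $v_n\to v$ locally uniformly, and $v=c+\ret(5P^4v)$.

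By \eqref{eq:step}, along a further subsequence $(Q_{j+k}-Q_j)/\eps_n$ converges to some $Z_k\in\cZ_P$ for each integer $k$. Then $|v-Z_k|\le1$ in the interior of the limit of $S_{j+k}$. Proposition~\ref{prop:liou}, applied in the rest frame of $P$ with $b=\sqrt{1-|\ell|^2}$, shows that $v-c(u\cdot X)\pr_mP\in\cZ_P$. By the choice of $Q_j$, $v$ is orthogonal to $\cZ_P$ in $L^2(B)$. This identifies $v$, so the whole sequence converges.

If $F_j^*/\eps_n\to0$, then $v=0$, and \eqref{eq:approx} shows that $v_n\to0$ uniformly on $S_j$.
\end{proof}

\begin{prop}\label{prop:iter}
There is $\eta_0=\eta_0(\ell)$ such that the following holds for $\eta\le\eta_0$. Let $p\in\{2,3\}$, $\kappa>0$, and $\omega_j=\kappa M_j^5\la t_j\ra^{-p-1}$. Let $J$ be large. If $e_j\le\omega_j$ for $j\le J$ and $F_j^*\le\omega_j$ for $j>J$, then $e_j\les\omega_j$ for all $j$.
\end{prop}

\begin{proof}
We claim that there is an integer $L=L(\ell)$ such that
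\begin{equation}\label{eq:key}
e_j\le10^{-4}\max_{i\in I(j,L)}e_i+LF_j^*\qquad\text{if }\eta\le1/L,\quad t_j\ge\max(2T,L\lambda_j).
\end{equation}
Otherwise there are counterexamples with $L=n\to\infty$. Lemma~\ref{lem:blow} applies to them with $\eps_n=10^4e_j$ and gives $e_j/\eps_n\to0$, which is absurd.

Take $\eta_0\ll1/L$. By \eqref{eq:slow}, inequality \eqref{eq:key} applies to all large $j$, and for $i\in I(j,L)$ we have $t_i\ge t_j/3$ and $M_i\le2M_j$. Thus $\omega_i\le2^53^4\omega_j$. The numbers $N_j=\max_{i\le j}e_i/\omega_i$ therefore satisfy
\[
N_j\le\max\big(1,\tfrac12N_{j+L}+L\big).
\]
If $N_j>4L$ for some $j$, then $N_{j+kL}\ge(3/2)^kN_j$ for all $k$. But $N_j=O((1+C\eta)^j)$ by \eqref{eq:slow} and Lemma~\ref{lem:rough}. Since $\eta L\ll1$, this is impossible.
\end{proof}

From now on $\eta\le\eta_0$, and we assume that $T_+$ exceeds the threshold defining large indices. By \eqref{eq:F}, Lemma~\ref{lem:rough} and \eqref{eq:step}, the proposition gives, for large $j$ and $k\ge j$,
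\begin{equation}\label{eq:stage1}
e_j\le AM_j^5t_j^{-3},\qquad|m_{j+1}-m_j|\le AM_j^5\lambda_jt_j^{-3},\qquad M_j^{-4}-M_k^{-4}\le At_j^{-2}.
\end{equation}
The last bound follows by summing $M_i^{-4}-M_{i+1}^{-4}\le4M_i^{-5}|m_{i+1}-m_i|$.

Summing \eqref{eq:step} twice loses a power of $t$ in the position of the soliton. In the next proposition we recover this power from the motion of the center of mass.

\begin{prop}\label{prop:decay}
Suppose that $T_+=\infty$ and that the $m_j$ lie between two positive constants. Allow $A$ to depend on these, and implicit constants to depend on $A$. Let $p\in\{2,3\}$ and $0<\kappa\les1$. Assume that $e_j\les\kappa$ for all $j$, and that for large $j$
\begin{equation}\label{eq:Fp}
|F_j|\les\kappa\,t_j^{-p}(t_j+|x|)^{-1}\qquad\text{on }\{\tau\ge\tfrac34t_j\}.
\end{equation}
Then $e_j\les\kappa\la t_j\ra^{-p-1}$, and $Q_j$ converges to a soliton $Q_+$ with $d_j(Q_j,Q_+)\les\kappa\la t_j\ra^{1-p}$. If $\ell_+$ is the velocity of $Q_+$, then $v=\psi-Q_+$ satisfies \eqref{eq:bound} for $t-|x|\ge A$, with $C\les\kappa$.
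\end{prop}

\begin{proof}
The bound on $e_j$ is Proposition~\ref{prop:iter}. By \eqref{eq:step}, charges and velocities converge at the rate $\kappa t_j^{-p}$. The positions at time $t_j$ of all $Q_k$, $k\ge j$, differ by $\les\sum_{k\ge j}\kappa\la t_k\ra^{-p-1}(1+t_k-t_j)$, and this sum converges. This gives $Q_+$ and the bound on $d_j(Q_j,Q_+)$. Since $|\psi|\les\la r\ra^{-1}$ for $t\ge T$, relations \eqref{eq:split}, \eqref{eq:chain} and \eqref{eq:geom} imply for large $j$
\begin{equation}\label{eq:shell}
\psi-Q_j=F_j+O(\kappa t_j^{-p-1}\la r\ra^{-1})\qquad\text{on }S_j .
\end{equation}

Pass to the rest frame of $Q_+$, and write $\phi=\phi_{m_+}=Q_+$. The $Y_j$ are at bounded distance from the time axis, at times $\sigma_j=\sqrt{1-|\ell_+|^2}\,t_j+O(1)$. On $S_j$ we have $t-|x|=\sigma_j+O(1)$ and $\la r\ra\approx\la x\ra$. The world line $x=\xi_j(t)$ of $Q_j$ has $|\dot\xi_j|\les\kappa t_j^{-p}$. For large $t\in[\sigma_j,\sigma_{j+1})$ put
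\[
\xi(t)=\xi_j(t)=O(\kappa t^{1-p}),\qquad z(t,x)=\phi_{m_j}(x-\xi(t))-\phi(x).
\]
We claim that
\begin{equation}\label{eq:vz}
|z|\les\kappa t^{-p}\la x\ra^{-1}+|\xi|\la x\ra^{-2},\qquad |v-z|\les\kappa t^{-p-1}\quad\text{for }|x|\le t/2 .
\end{equation}
The first bound is clear. For the second, note that $(t,x)\in S_i$ with $t_i\approx t$ and $|i-j|\les\la x\ra$. Each of the differences $Q_{k+1}-Q_k$ between $i$ and $j$ is $O(\kappa t^{-p-1}\la x\ra^{-1})$ at this point. Finally, $Q_j$ differs from $\phi+z$ only by the Lorentz contraction, which is $O(|\dot\xi_j|^2)$.

We have $\pr_{tt}v+Hv=N(v):=(\phi+v)^5-\phi^5-5\phi^4v$. Let $\chi$ be a smooth function of $|x|/t$, equal to $1$ for $|x|\le t/4$ and to $0$ for $|x|\ge t/2$. With the vector $Z=\nabla\phi$ set
\begin{equation}\label{eq:b}
b_0=\la v,\chi Z\ra,\qquad b_1=\la v,\chi_tZ\ra,\qquad b_2=\la v,\,2(\nabla\chi\cdot\nabla)Z-(\Box\chi)Z\ra .
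\end{equation}
Since $HZ=0$,
\begin{equation}\label{eq:ode}
(b_0'-2b_1)'=b_2+\la N(v),\chi Z\ra .
\end{equation}
By \eqref{eq:vz}, $b_1=O(\kappa t^{-p-1})$ and $b_2=O(\kappa t^{-p-2})$. For fixed $t$ the function $\phi+z$ is a static soliton. So $N(z)=Hz$, which is orthogonal to $Z$. Comparing $N(v)$ with $N(z)$ we get
\begin{equation}\label{eq:null}
|\la N(v),\chi Z\ra|\les(t^{-p}+|\xi|)\,\kappa t^{-p-1}\les\kappa t^{-p-2}.
\end{equation}
Since $\phi_{m_j}-\phi$ is even and $Z$ is odd,
\begin{equation}\label{eq:b0}
b_0=-E\xi+O(|\xi|/t)+\la v-z,\chi Z\ra,\qquad E=\|\pr_1\phi\|_2^2=\frac{\sqrt3\,\pi^2}4 .
\end{equation}
The last pairing is $O(\kappa t^{-p})$, so $b_0\to0$. By \eqref{eq:ode}, $b_0'-2b_1$ has a limit, which must then be zero. Integrating twice from infinity gives $b_0=O(\kappa t^{-p})$, hence $\xi=O(\kappa t^{-p})$.

Taylor's formula now shows that on $S_j$
\begin{equation}\label{eq:taylor}
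Q_j-\phi=(m_j-m_+)\pr_m\phi-\xi(\sigma_j)\cdot\nabla\phi+O\big((|\dot\xi_j|+\kappa t_j^{-2p})\la x\ra^{-1}\big).
\end{equation}
With \eqref{eq:Fp} and \eqref{eq:shell}, this gives $|v|\les\kappa t_j^{-p}\la r\ra^{-1}$ on $S_j$. In the original frame $t-|x|\approx t_j$ and $\la r\ra\approx\la x-\ell_+t\ra$ on $S_j$, which completes the proof.
\end{proof}

\section{The iteration scheme: the tail}\label{sec:tail}

In this section $\psi$ satisfies the assumptions of Theorem~\ref{thm:main}, and constants may depend on $\psi$. Approximate the data of $\psi_L$ by test functions. This shows that for every $\eta>0$ the solution is $\eta$-close from every sufficiently late time, always with the same $P^t$. We build the chain with $\eta=\eta_0$; its tails are then the chains belonging to smaller $\eta$. Consequently
\[
\lambda_j=o(t_j),\qquad\gamma(t)=\ell t+o(t),\qquad\ell_j\to\ell,\qquad \sup_{t_j\le t\le t_{j+1}}|m(t)/m_j-1|\to0 .
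\]
Thus $t_j^2M_j^{-4}\to\infty$, and the last bound in \eqref{eq:stage1} shows that $M_k$ is bounded. The first two then give $e_j\les t_j^{-3}$ and $m_j\to m_+\ge0$.

On $\{0\le t\le|x|\}$ the retarded time is bounded above, so $|\psi|\les\la x\ra^{-1}$ there by Lemma~\ref{lem:rough}. The backward cone of such a point satisfies $|x'|-t'\ge|x|-t$. Hence $\psi-Q_-=\psi_0+\ret(\psi^5-Q_-^5)$ implies
\begin{equation}\label{eq:ext}
|\psi-Q_-|\les\la x\ra^{-1}\la|x|-t\ra^{-2}\qquad(0\le t\le|x|).
\end{equation}

\begin{lemma}\label{lem:U}
With $U$ as in \eqref{eq:U}, $F_j=U+o\big(t_j^{-2}(t_j+|x|)^{-1}\big)$ uniformly on the set $\{\frac34t_j\le\tau\le2t_j\}$.
\end{lemma}

\begin{proof}
The term $\psi_0$ belongs to the error by the remark after \eqref{eq:free}. Let $\rho_\pm(X)$ be the distance from $X$ to the line $\R u_\pm$, measured in the rest frame of that line. Put
\[
G_j=t_j^5\big(\one_{\tau<t_j/2}(\psi^5-Q_j^5)\big)(t_j\,\cdot),\qquad G=\one_{t<|x|}\big(m_-^5\rho_-^{-5}-m_+^5\rho_+^{-5}\big).
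\]
Away from the two lines and from the surface $t=|x|$, the following limits are locally uniform. First, $t_jQ_j(t_j\,\cdot)\to m_+/\rho_+$. In $\{t>|x|\}$ the function $t_j\psi(t_j\,\cdot)$ has the same limit, because $\psi=Q_i+O(t_i^{-3})$ on $S_i$. In $\{t<|x|\}$ it tends to $m_-/\rho_-$, by \eqref{eq:ext}. Hence $G_j\to G$ in the same sense.

Let $t_jX_j$ be any points in the set of the lemma, with $X_j=(s_j,x_j)$. Then $s_j-|x_j|\approx1$. Along a subsequence, the cones $C(X_j)$ converge locally to a backward cone or a null plane that passes through a point $(s,0)$ with $s>0$. The limit meets the exceptional set in a set of measure zero. Thus $D_j(y)=|G_j-G|(s_j-|x_j-y|,y)$ tends to zero almost everywhere. By \eqref{eq:far}, $D_j\les\la y\ra^{-5}$, so $\la y\ra D_j\to0$ in $L^1\cap L^2$. Therefore
\[
(1+|x_j|)\,|\ret(G_j-G)(X_j)|\le\int\Big(1+\frac{1+|y|}{|x_j-y|}\Big)D_j(y)\,dy\to0 .
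\]
Since $U$ is homogeneous of degree $-3$, it remains to show that $\ret G=U$ for $t>|x|$. By \eqref{eq:rad},
\[
\ret\big(\one_{t<|x|}|x|^{-5}\big)=\frac1{2|x|}\int_{t-|x|}^{t+|x|}\frac{8\,ds}{3s^3}=\frac83\,\frac t{(t^2-|x|^2)^2}.
\]
The set $\{t<|x|\}$ is Lorentz invariant. Hence $\ret(\one_{t<|x|}\rho_\pm^{-5})=\frac83(u_\pm\cdot X)(X\cdot X)^{-2}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The charge and the velocity.} Apply Lemma~\ref{lem:blow} to the sequence of all $j\to\infty$, with $\eps_j=C_0t_j^{-3}$ and $C_0$ large. By Lemma~\ref{lem:U} its hypothesis holds with $c=U(1,\ell)/C_0$. Call the limit $v_*$. Comparing the conclusions for $j$ and $j+1$, we find that
\[
\eps_j^{-1}(Q_{j+1}-Q_j)(Y_j+\lambda_j\,\cdot)\to v_*-v_*(\cdot-(1,\ell))=c\sqrt{1-|\ell|^2}\,\pr_mP+\nu\cdot\nabla P
\]
for some $\nu\in\R^3$. Here we used that translation along the world line changes an element of $\cZ_P$ only by a combination of the $\pr_iP$. This tangent vector has no velocity component. Reading off the parameters gives
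\[
m_{j+1}-m_j=\Big(-\frac83\,\frac{q\cdot u_+}{1-|\ell|^2}+o(1)\Big)\lambda_jt_j^{-3},\qquad\ell_{j+1}-\ell_j=o(\lambda_j^{1/2}t_j^{-3}).
\]
As $\lambda_j=t_{j+1}-t_j=o(t_j)$, summation yields
\begin{equation}\label{eq:mlaw}
m_j-m_+=\frac43\,\frac{q\cdot u_+}{(1-|\ell|^2)\,t_j^2}+o(t_j^{-2}).
\end{equation}
This proves (iii).

Let $m_+>0$ from now on. Then $\ell_j-\ell=o(t_j^{-2})$. By \eqref{eq:F}, Proposition~\ref{prop:decay} applies with $p=2$ and $\kappa=1$. For $t-|x|\le A$ we use $|\psi|+Q_+\les\la x\ra^{-1}$, and \eqref{eq:bound} follows. It gives $\|\Box v(t)\|_2\les\la t\ra^{-2}$, so $v$ scatters.

\emph{The position.} We return to the rest frame and the notation in the proof of Proposition~\ref{prop:decay}. Moving the origin changes $U$ by $O(t^{-1}(t-|x|)^{-3})$, which is negligible. Combining \eqref{eq:shell}, \eqref{eq:taylor}, \eqref{eq:mlaw} and Lemma~\ref{lem:U}, we obtain on $S_j$
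\begin{equation}\label{eq:almost}
v=\frac{4q^0}{3(t-|x|)^2}\,\pr_m\phi-\xi(\sigma_j)\cdot\nabla\phi+U+o(t_j^{-2}\la x\ra^{-1}).
\end{equation}
Recall that $\xi=O(t^{-2})$. For $0<|\hat x|\le\frac12$, the odd parts of $t^3v(t,t\hat x)$ and of $t^3(v-z)(t,t\hat x)$ therefore both converge to the odd part of $U(1,\hat x)$.

Define $\tilde b_0,\tilde b_1,\tilde b_2$ by \eqref{eq:b}, with $U$ in place of $v$ and $\tilde Z=m_+\nabla|x|^{-1}$ in place of $Z$. All the test functions are odd. By \eqref{eq:vz}, \eqref{eq:b0} and dominated convergence,
\[
b_0-\tilde b_0=-E\xi+o(t^{-2}),\qquad b_1-\tilde b_1=o(t^{-3}),\qquad b_2-\tilde b_2=o(t^{-4}).
\]
Since $\Box U=0$ and $\Delta\tilde Z=-4\pi m_+\nabla\delta_0$,
\[
(\tilde b_0'-2\tilde b_1)'=\tilde b_2+4\pi m_+\nabla U(t,0)=\tilde b_2+\frac{32\pi m_+}3\,\vec q\;t^{-4}.
\]
Subtract this from \eqref{eq:ode}, where the nonlinear term is now $O(t^{-5})$ by \eqref{eq:null}. Integrating twice from infinity, we get
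\[
\xi(t)=\frac{16\pi m_+}{9E}\,\vec q\;t^{-2}+o(t^{-2})=\frac{64\,m_+}{9\sqrt3\,\pi}\,\vec q\;t^{-2}+o(t^{-2}).
\]
Inserting this in \eqref{eq:almost} proves \eqref{eq:tail}.

\emph{The case $q=0$.} We work in the original frame. Now $Q_+$ is a translate of $Q_-$, so $|Q_+-Q_-|\les\la r\ra^{-2}$. With \eqref{eq:bound} and \eqref{eq:ext} this gives, on all of spacetime,
\begin{equation}\label{eq:twosided}
|v|\les\la r\ra^{-1}\la t-|x|\ra^{-2}+\la r\ra^{-2}.
\end{equation}
We also have $d_j(Q_j,Q_+)\les t_j^{-1}$. By \eqref{eq:sol} and \eqref{eq:far},
\[
|\psi^5-Q_j^5|\les(t_j+|x|)^{-5}\big(\la t-|x|\ra^{-2}+t_j^{-1}\big)\qquad\text{on }\Omega_j .
\]
The second term contributes $t_j^{-3}(t_j+|x|)^{-1}$ to $F_j$. For the first we use \eqref{eq:rad}. Its inner integral is at most $\int_0^\infty(t_j+\rho)^{-4}\la s-2\rho\ra^{-2}d\rho\les t_j^{-2}s^{-2}$, because $s\ge t-|x|\gtrsim t_j$. So this term contributes $t_j^{-2}(t^2-|x|^2)^{-1}\les t_j^{-3}(t_j+|x|)^{-1}$. If $f\in\cX_3$, then \eqref{eq:Fp} holds with $p=3$, and Proposition~\ref{prop:decay} proves (ii).
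\end{proof}

\section{The tail on the stable manifold}\label{sec:manifold}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
Write $\phi=\phi(\cdot,1)$ and $\|f\|=\|f\|_{\cX_3}$. Since $g_0$ decays exponentially, the full perturbation in \eqref{eq:data} has $\cX_3$-norm $O(\|f\|)$.

\emph{Uniform bounds.} By the theorem of \cite{KNS}, $\psi$ is $\eta_0$-close from time $0$, with $\ell=0$ and $\psi_L=0$. Let $T_1$ be a large constant. If $\delta$ is small in terms of $T_1$, then $T_+>T_1$ and we may take $P^t=\phi$ for $t\le T_1$, by continuous dependence. The constants $A$ do not depend on $T_1$ or $f$. Use \eqref{eq:stage1} starting from an index with $T_1/2\le t_j\le T_1$. It shows first that $M_k\le2M_j$, and then that $|m_k-m_j|\le AT_1^{-2}$, for all $k\ge j$. Hence $m_k\approx1$ for all $k$, $T_+=\infty$, and $|\psi|\les\la r\ra^{-1}$. Moreover
\[
\kappa:=\|f\|+\sum_je_j\les1 .
\]

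We show that $\kappa\les\|f\|$. First, for each $n$,
\begin{equation}\label{eq:finite}
|\psi-\phi|\le C_n\|f\|\la x\ra^{-1}\qquad\text{for }0\le t\le|x|+n .
\end{equation}
Indeed, in this region $w=\psi-\phi$ solves $w=\psi_0+\ret(\one_{t\ge0}\tilde Vw)$ with $|\tilde V|\le C_n\la x\ra^{-4}$. On a bounded time interval we use Gronwall's inequality, and the rest of $\tilde V$ has small norm $\|\cdot\|_{C(X)}$. This bounds $\sup|w|$ by $C_n\|f\|$, and the equation then gives \eqref{eq:finite}. By the minimizing property of $Q_j$, it follows that $d_j(Q_j,\phi)+e_j\le C_j\|f\|$ whenever $t_{j+2}\le T_1$.

Let $X\in S_i$. Then $|\psi-Q_i|\les\kappa$ on all of $C(X)$. Where $\tau\ge0$ this is \eqref{eq:chain}. Where $\tau<0$ it follows from \eqref{eq:finite} and from summing \eqref{eq:sol} along $\phi,Q_0,\dots,Q_i$. So $\psi-Q_i=\psi_0+\ret(\psi^5-Q_i^5)$ gives $|\psi-Q_i|\les\kappa\la r\ra^{-1}$ on $S_i$. By \eqref{eq:far}, estimate \eqref{eq:sol} applies on $\Omega_j$ for every index up to $j$. Summing once more, we get $|\psi-Q_j|\les\kappa/r$ on $\Omega_j$. This proves \eqref{eq:Fp} with $p=2$. Hence $e_j\les\kappa\la j\ra^{-3}$, and
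\[
\kappa\le C_n\|f\|+C\kappa n^{-2}\qquad\text{if }t_{n+2}\le T_1 .
\]
Choosing $n$ large, then $T_1$, then $\delta$, we obtain $\kappa\les\|f\|$.

Proposition~\ref{prop:decay} and \eqref{eq:finite} now give $d_0(\phi,Q_+)\les\|f\|$, and \eqref{eq:bound} with $C\les\|f\|$. As before, $v$ scatters. So Theorem~\ref{thm:main}(i) applies with $P^t=Q_+$. It produces the same $Q_+$, because $\|\psi(t)-Q(t)\|_\infty\to0$ for at most one soliton $Q$.

By \eqref{eq:finite}, estimate \eqref{eq:ext} also gains the factor $\|f\|$. If $q=0$, every input in the proof of Theorem~\ref{thm:main}(ii) thus carries this factor. That proof applies to the present chain, and yields \eqref{eq:twosided} and the case $p=3$ of \eqref{eq:bound} with constants $O(\|f\|)$.

\emph{Proof of \eqref{eq:generic}.} Let $q(f)=q(f')=0$ and $\eps=\|f-f'\|>0$. After a translation of size $O(\delta)$ we have $Q_+=\phi$ and $Q_+'=\phi(\cdot-x_0)$, with $\beta:=|x_0|\les\delta$. The difference $w=\psi-\psi'$ is bounded in $\cE$, has $\|w[0]\|_{\cX_3}\les\eps$, and solves
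\[
\pr_{tt}w+Hw=G,\qquad|G|\les\la x\ra^{-4}\big(\delta\la(t-|x|)_+\ra^{-3}+\beta\big)|w| .
\]
By the inequalities of H\"older and Sobolev,
\begin{equation}\label{eq:G}
\|G(t)\|_2+\|\la x\ra^{-1}G(t)\|_1\les(\delta\la t\ra^{-5/2}+\beta)\|w[t]\|_\cE .
\end{equation}
On $g_0^\perp$ we have $H\ge0$. The linear flow conserves $\|w_t\|_2^2+\la Hw,w\ra$, so $\|V^{1/2}w\|_2$ grows at most linearly there, and the flow has norm $O(\la t\ra)$ on $\cE$. The unstable mode of $w$ is bounded and can be integrated from $t=\infty$. Thus
\[
\|w[t]\|_\cE\les\eps\la t\ra+\int_0^t\la t-s\ra\|G(s)\|_2\,ds+\int_t^\infty e^{-k_0(s-t)}\|G(s)\|_2\,ds .
\]
For large real $n$, the finite number $N=\sup_t\la t\ra^{-1}e^{-t/n}\|w[t]\|_\cE$ therefore obeys $N\les\eps+(\delta+\beta n^2)N$. So there is $c_0>0$ such that, if $\beta n^2\le c_0$,
\begin{equation}\label{eq:w}
\|w[t]\|_\cE\les\eps\la t\ra\quad(t\le2n),\qquad\beta\les\eps n+\delta n^{-3}.
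\end{equation}
The second bound follows from the first, since $w(n)=Q_+-Q'_++O(\delta n^{-3})$ on the unit ball.

Now fix $n$ by $n^3=\delta^{1/2}/\eps$; it is large, since $\eps\le2\delta$. Then $\beta n^2\le c_0$. Otherwise we could use \eqref{eq:w} with the smaller, but still large, number $(c_0/\beta)^{1/2}$, and would get $c_0\les\delta^{1/2}$. So \eqref{eq:w} holds, and $\beta\les\eps n$.

Test the equation with $\zeta=\theta((t+|x|)/n)\,\pr_m\phi$, where $\theta$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $\rho=|x|$,
\[
(\pr_{tt}+H)\zeta=-\frac{2\theta'}{n\rho}\,\pr_\rho(\rho\,\pr_m\phi)=O\big(n^{-1}\rho^{-1}\la\rho\ra^{-3}\big),
\]
and this radial function is supported in $n\le t+\rho\le2n$. Integration by parts over $t\ge0$ gives
\[
\la w_t(0),\zeta(0)\ra-\la w(0),\zeta_t(0)\ra=\iint w\,(\pr_{tt}+H)\zeta-\iint G\zeta .
\]
The left side equals the pairing in \eqref{eq:generic} up to $O((\delta+n^{-3})\eps)$. By \eqref{eq:G} and \eqref{eq:w}, the last integral is $O(\delta\eps+\eps^2n^3)$. In the other integral write $w=(Q_+-Q_+')+(v-v')$. The spherical means of $Q_+-Q_+'$ are $O(\beta^2)$, so this part contributes $O(\eps^2n^2)$. The part $v-v'$ contributes $O(\delta n^{-3})$, by \eqref{eq:bound} with $p=3$ where $\rho\le n/4$, and by \eqref{eq:twosided} where $\rho\ge n/4$. All these errors are $O(\delta^{1/2}\eps)$, which proves \eqref{eq:generic}.

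Finally, fix a smooth radial $f^*\in\Sigma_0$, supported in the unit ball, with $\la f_2^*,\pr_m\phi\ra\ne0$. The inequality in \eqref{eq:generic} extends to the closure of $\{q=0\}$. For small $\delta$, this closure therefore meets each line parallel to $f^*$ at most once. Its complement is open and dense in both classes of data.
\end{proof}

\section{Linear theory: a Liouville theorem}\label{sec:liouville}

We use two classical facts. First, every solution of $Hw=0$ with $|w|\les\la x\ra^{-1}$ is a linear combination of $\pr_m\phi$ and the $\pr_i\phi$, see \cite{BE}. Second, for real $\omega\ne0$ the equation $(H-\omega^2)w=0$ has no nonzero outgoing or incoming solution, see \cite{Ag}. By the Fredholm alternative, $I-K_\omega$ is therefore invertible on the bounded continuous functions, where $K_\omega$ is the compact operator
\[
K_\omega w(x)=\int\frac{e^{-i\omega|x-y|}}{4\pi|x-y|}V(y)w(y)\,dy .
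\]

\begin{lemma}\label{lem:static}
A bounded continuous solution of $w=\ret(Vw)$ on $\R^{1+3}$ is independent of $t$.
\end{lemma}

\begin{proof}
We localize in frequency, as in the proof of Wiener's lemma. Fix $\omega\ne0$. Let $\chi(t)$ be a Schwartz function with Fourier support in $[\omega-\eps,\omega+\eps]$, and let $\tilde w=e^{-i\omega t}(\chi*_tw)$. Then
\[
\tilde w(t,x)=\int\frac{e^{-i\omega|x-y|}}{4\pi|x-y|}V(y)\,\tilde w(t-|x-y|,y)\,dy .
\]
Bernstein's inequality gives $\|\pr_t\tilde w\|_\infty\le\eps\|\tilde w\|_\infty$. Hence
\[
\|(I-K_\omega)\tilde w(t)\|_\infty\le\eps\|V\|_1\|\tilde w\|_\infty
\]
for every $t$, and $\tilde w=0$ if $\eps$ is small. So the Fourier transform of $w(\cdot,x)$ is supported at the origin. This makes $w(\cdot,x)$ a bounded polynomial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liou}]
We have $|Z_{k+1}-Z_k|\le2$ where two consecutive shells overlap. The space $\cZ$ is finite dimensional and invariant under time translation, so
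\[
|Z_{k+1}-Z_k|\les\la x\ra^{-1}+|t-bk|\la x\ra^{-2}
\]
everywhere. Summing up to the shell that contains $(t,x)$ gives
\begin{equation}\label{eq:growth}
|v(t,x)|\les(1+|t|/\la x\ra)^2 .
\end{equation}
This proves the first claim.

Now let $v=c+\ret(Vv)$ and $|s|<b/2$. The points $(t,x)$ and $(t\pm s,x)$ lie in a common shell, and the $Z_k$ are affine in $t$. So $v(t+s)+v(t-s)-2v(t)$ is bounded by $4$. By Lemma~\ref{lem:static} it is independent of $t$. Letting $s\to0$ gives $\pr_t^3v=0$. Thus $v=v_0+tv_1+t^2v_2$, and $|v_i(x)|\les\la x\ra^{-i}$ by \eqref{eq:growth}.

The equation $\pr_{tt}v+Hv=0$ says that $Hv_2=Hv_1=0$ and $Hv_0=-2v_2$. In view of its decay, $v_2$ is a combination of the $\pr_i\phi$. For a smooth cutoff $\chi_R$ to $|x|\les R$,
\[
2\la v_2,\chi_Rv_2\ra=-\la v_0,H(\chi_Rv_2)\ra=O(R^{-1}),
\]
so $v_2=0$. Write $v_1=\alpha\,\pr_m\phi+\nu\cdot\nabla\phi$. Since $\int V\pr_m\phi=\pr_m\int\phi_m^5=4\pi$ and $\int V\nabla\phi=0$, the integral equation at $t=0$ reads
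\[
v_0=c-\alpha+(-\Delta)^{-1}(Vv_0).
\]
Pair this with $V\pr_m\phi$ and use $(-\Delta)^{-1}(V\pr_m\phi)=\pr_m\phi$. The result is $4\pi(c-\alpha)=0$. It follows that $Hv_0=0$ and $|v_0|\les\la x\ra^{-1}$, so $v_0\in\cZ$. Hence $v-c\,t\,\pr_m\phi\in\cZ$.
\end{proof}

\end{document}
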